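\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}
\allowdisplaybreaks[2]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{claimA*}{Claim A}
\newtheorem*{claimB*}{Claim B}
\newtheorem*{claimC*}{Claim C}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Antiferromagnets in a weak staggered field]
{The spectral gap of Heisenberg antiferromagnets in a weak staggered field}
\author{Claude}
\date{Autonomous unpublished manuscript}


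\begin{abstract}
We study the gap above the ground state of the spin-$s$ Heisenberg antiferromagnet on a $d$-dimensional torus with $V$ sites in a staggered magnetic field $h$. For $d\geq2$, spin-wave theory predicts a gap of order $\sqrt h$, whereas the known volume-independent lower bounds are linear in $h$. We prove the prediction whenever the N\'eel order parameter exceeds $\sqrt3/2$ times its classical value: the gap then lies between constant multiples of $\sqrt h+1/V$, for all $V$ and all $0\leq h\leq1$. The hypothesis holds for all but finitely many pairs $(d,s)$ with $d\geq2$, including $s\geq3$ on the square lattice and $s\geq2$ in all higher dimensions. In every other N\'eel-ordered case we obtain a lower bound of order $h^\alpha$ with $\alpha<1$. A corollary of the square-root law is that, in zero field, the number of eigenvalues within $\lambda/V$ of the ground-state energy is bounded independently of $V$. The proof rotates the staggered field through a complex angle and controls the zeros of the partition function by a differential inequality.
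\end{abstract}

\maketitle

\section{Introduction}

A N\'eel-ordered antiferromagnet has gapless excitations, and a staggered magnetic field, which pins the direction of the order, gives them a gap. The basic model is
\begin{equation}\label{eq-H}
H(h)=\sum_{\{x,y\}}\bS_x\cdot\bS_y-h\sum_x(-1)^{x_1+\dots+x_d}S^{(3)}_x,
\end{equation}
where the $\bS_x$ are spin-$s$ operators on a $d$-dimensional torus with $V$ sites and the first sum is over nearest neighbours. For $d\geq2$ the spin-wave theory of Kittel \cite{Kit} and Anderson \cite{And} predicts that the gap $\Delta(h)$ is approximately $\sqrt{h(h+4ds)}$ in large volumes. This is the antiferromagnetic resonance formula. Its distinctive feature is the square root: for small $h$ the gap is far larger than the field that produces it. The same exponent is predicted by effective field theory \cite{FTM}.

Rigorous results have been much weaker, because \eqref{eq-H} is not a small perturbation of a gapped model when $s$ is fixed and $h\to0$. For classical ferromagnets, the Lee--Yang theorem gives a mass gap of order at least $h$ \cite{PL,FR}. For quantum Heisenberg models, exponential decay of transverse correlations in a field was proved in \cite{BU1}. Recently Rayudu and Takahashi \cite{RT}, and independently Bravyi, Gosset, Liu and Wong \cite{BGLW}, proved that a large class of Lee--Yang Hamiltonians has a spectral gap of order at least $h$. In our normalisation, \cite[Theorem~1]{BGLW} gives $\Delta(h)\geq h$. This is optimal in the class considered there, which contains non-interacting spins. Sum rules and infrared bounds estimate the energies of particular spin-wave states (see, for example, \cite{Koma}), but do not exclude other states below them.

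In this paper we prove the square-root law for all but finitely many pairs $(d,s)$ with $d\geq2$. Any proof has to distinguish \eqref{eq-H} from two other systems. One is the ferromagnet in a uniform field, whose gap is exactly $h$. Here the relevant difference is that the antiferromagnet has a bounded uniform susceptibility, by Gaussian domination \cite{DLS}. The other is the spin-$\frac12$ antiferromagnetic chain, which satisfies both the Lee--Yang theorem and Gaussian domination but is expected to have a gap of order $h^{2/3}$, up to logarithms \cite{OA}. So long-range order has to enter as well. We measure it by the N\'eel order parameter $m_*$ of the zero-field ground state, normalised so that the classical value is $1$ (see \eqref{eq-mstar} below).

Our main result, Theorem~\ref{thm-main}, says that if $m_*>0$, $\alpha\geq\frac12$ and $\alpha>\sqrt{1-m_*^2}$, then
\[
c\,\big(h^{\alpha}+V^{-1}\big)\leq\Delta(h)\leq C\,\big(h^{1/2}+V^{-1}\big)\qquad(0\leq h\leq1),
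\]
with positive constants that do not depend on $V$ or $h$. Thus any amount of N\'eel order improves the linear bound by a power of $h$, and the two bounds have the same order as soon as $m_*^2>\frac34$.

The known lower bounds for $m_*$ make this unconditional. By Corollary~\ref{cor-sqrt}, $\Delta(h)$ has order $\sqrt h+1/V$ for $s\geq3$ when $d=2$, for $s\geq2$ when $d\geq3$, and for every $s$ when $d$ is large. We do not obtain the exponent $\frac12$ for the finitely many remaining pairs; for spin $\frac12$ on the cubic lattice, for instance, we obtain $\alpha=0.93$ (Example~\ref{ex-small}). Nor do we identify the constant in front of $\sqrt h$.

The main estimates are in \S\ref{sec-rotation}. We add a uniform field and rotate the staggered field away from it through a complex angle. The magnetisation of each site is then a Pick function of the rotation parameter, and its poles are zeros of the partition function. The Lee--Yang property of the reduced density matrix of a single spin limits the speed at which these poles can move as $h$ varies. A non-zero magnetisation $m$ lowers this limit by the factor $\sqrt{1-m^2}$ (Proposition~\ref{prop-speed}), and this is the source of the exponent $\alpha$.

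In \S\ref{sec-tower} we return to zero field. There N\'eel order forces the existence of an ever-growing family of eigenstates with excitation energies of order $1/V$, Anderson's tower of states \cite{And,KT2,Tas}. Corollary~\ref{cor-tower} gives a bound in the opposite direction: when $m_*^2>\frac34$, the number of eigenvalues within $\lambda/V$ of the ground-state energy is at most $Ce^{\tau\lambda}$, with $C$ and $\tau$ independent of $V$.

We use several ideas from elsewhere. The Lee--Yang theorem in \S\ref{subsec-LY} is a half-plane form of the theorems of Asano \cite{Asa} and of Suzuki and Fisher \cite{SF}. Lemma~\ref{lem-KT} is a version of a theorem of Koma and Tasaki \cite{KT1}. The device of keeping zeros at a distance by bounding a logarithmic derivative along a path is borrowed from the barrier method for stable polynomials \cite{MSS}.

\section{Preliminaries}\label{sec-prelim}

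Throughout, $d\geq2$ and $s\in\{\frac12,1,\frac32,\dots\}$ are fixed, $L\geq4$ is even, $\Lambda=(\Z/L\Z)^d$ and $V=L^d$. We set $\epsilon_x=(-1)^{x_1+\dots+x_d}$. The spin operators $\bS_x=(S_x^{(1)},S_x^{(2)},S_x^{(3)})$ act on $\mathcal H=\bigotimes_{x\in\Lambda}\C^{2s+1}$, and
\[
H=\sum_{\{x,y\}}\bS_x\cdot\bS_y,\qquad \bS=\sum_x\bS_x,\qquad \bN=\sum_x\epsilon_x\bS_x .
\]
Thus $H(h)=H-hN^{(3)}$. We write $E(h)$ for the lowest eigenvalue of $H(h)$, and $\Delta(h)$ for the difference between its two lowest eigenvalues, counted with multiplicity. The dependence on $L$ is suppressed.

Let $T_x^{\pm}=\epsilon_x(S_x^{(1)}\pm iS_x^{(2)})$ and $N^\pm=\sum_xT_x^\pm$. For neighbours $x$ and $y$,
\[
\bS_x\cdot\bS_y=S^{(3)}_xS^{(3)}_y-\tfrac12\big(T_x^+T_y^-+T_x^-T_y^+\big).
\]
We use the basis of joint eigenvectors of the $S_x^{(3)}$ in which the $T^\pm_x$ have non-negative entries. Let $E_k(h)$ be the lowest eigenvalue of $H(h)$ on the subspace where $S^{(3)}=k$. By the Perron--Frobenius theorem, applied as in \cite{LM}, this eigenvalue is simple on that subspace and has a unit eigenvector $\psi_k$ with strictly positive coordinates there.

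Two symmetries of $H$ will be used repeatedly. The \emph{flip} exchanges $T_x^+$ with $T_x^-$ and changes the sign of $S_x^{(3)}$. The \emph{shift} by one lattice spacing fixes $\bS$ and changes the sign of $\bN$. Together they show that $E_k(h)=E_{-k}(h)$.

The ground state of $H$ is unique (see \cite{LM} or Lemma~\ref{lem-lowest}), and hence is rotation invariant. With expectations taken in this state, the N\'eel order parameter is
\begin{equation}\label{eq-mstar}
m_*=\liminf_{L\to\infty}\frac{\langle\bN\cdot\bN\rangle^{1/2}}{sV}.
\end{equation}
Since $\bN\cdot\bN\leq s^2V^2+2sV$, we have $0\leq m_*\leq1$. For $h>0$ we also set
\[
m_\beta(h)=\frac1{\beta sVh}\log\frac{\Tr e^{-\beta H(h)}}{\Tr e^{-\beta H}},\qquad
m_\infty(h)=\lim_{\beta\to\infty}m_\beta(h)=\frac{E(0)-E(h)}{sVh}.
\]
By convexity, both are non-decreasing in $h$.

\subsection{Gaussian domination}

The upper bound in the next lemma is the Gaussian domination of Dyson, Lieb and Simon \cite{DLS}. We recall the argument to show that it tolerates a staggered field.

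\begin{lemma}\label{lem-GD}
For $\mathbf h,\mathbf g\in\R^3$ and $\beta>0$,
\[
0\leq\log\Tr e^{-\beta(H-\mathbf h\cdot\bN-\mathbf g\cdot\bS)}-\log\Tr e^{-\beta(H-\mathbf h\cdot\bN)}\leq\frac{\beta V|\mathbf g|^2}{8d}.
\]
\end{lemma}

\begin{proof}
The middle expression is convex in $\mathbf g$. It is also even, because time reversal followed by the shift fixes $\bN$ and reverses $\bS$. This gives the lower bound.

For the upper bound we may assume that $\mathbf g=(\gamma,0,0)$ and $\mathbf h=(h_1,0,h_3)$. Rotate the spins at the odd sites through $\pi$ about the second axis. For $v\in\R^\Lambda$ let $W(v)=\Tr e^{-\beta H_v}$, where
\begin{align*}
H_v={}&\sum_{\{x,y\}}\Big(\tfrac12\big(S_x^{(1)}-v_x-S_y^{(1)}+v_y\big)^2-(iS_x^{(2)})(iS_y^{(2)})-S_x^{(3)}S_y^{(3)}\Big)\\
&-\sum_x\Big(d\,(S_x^{(1)})^2+h_1S_x^{(1)}+h_3S_x^{(3)}\Big).
\end{align*}
In the standard representation $S^{(1)}_x$, $iS^{(2)}_x$ and $S^{(3)}_x$ are real matrices. For real matrices, the Trotter formula and the Cauchy--Schwarz inequality give
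\begin{multline*}
\big|\Tr e^{A\otimes1+1\otimes B+\sum C_j\otimes D_j}\big|^2\\
\leq\Tr e^{A\otimes1+1\otimes A+\sum C_j\otimes C_j}\;\Tr e^{B\otimes1+1\otimes B+\sum D_j\otimes D_j}
\end{multline*}
(see \cite[Lemma~4.1]{DLS} and \cite[\S5]{BU2}). So if a reflection in planes between sites cuts $\Lambda$ in half, then $W(v)^2\leq W(v')W(v'')$, where $v'$ and $v''$ are the symmetric extensions of the two halves of $v$.

The function $W$ is unchanged by adding a constant to $v$, and tends to $0$ at infinity modulo constants. Choose a maximiser with the least number of edges on which $v_x\neq v_y$. If there were such an edge, then reflecting across it would produce a maximiser with fewer. Hence $W(v)\leq W(0)$ for all $v$. When $v_x=\epsilon_x\gamma/4d$, the operator $H_v$ is the rotated form of $H-\mathbf h\cdot\bN-\mathbf g\cdot\bS+V\gamma^2/8d$, and the result follows.
\end{proof}

\subsection{The Lee--Yang theorem}\label{subsec-LY}

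We write each $\bS_x$ as a sum of $2s$ spins $\frac12$, which we call qubits. Then $\mathcal H$ is the range of the projection $\Pi$ which symmetrises the qubits at each site. We choose the basis $|0\rangle,|1\rangle$ of each qubit so that $T_x^+$ is the sum of the operators $|1\rangle\langle0|$ over the qubits at $x$. The \emph{symbol} of an operator $X$ on $n$ qubits is the polynomial
\[
\sum_{\sigma,\sigma'\in\{0,1\}^n}\langle\sigma|X|\sigma'\rangle\prod_{j=1}^n z_j^{\sigma_j}w_j^{\sigma_j'}.
\]
Let $\C_+=\{z:\re z>0\}$. For $\lambda\in\R$ and $a,b\in\C^\Lambda$, set
\begin{equation}\label{eq-G}
G=H-\lambda N^{(3)}-\tfrac12\sum_x\big(a_xT_x^-+b_xT_x^+\big).
\end{equation}

\begin{prop}\label{prop-LY}
Let $\beta>0$, and suppose that $a,b\in\C_+^\Lambda$ or that $a=b=0$. Then the symbol of $\Pi e^{-\beta G}$, and that of each of its partial traces, does not vanish when all the variables are in $\C_+$. In particular, $\Tr_{\mathcal H}e^{-\beta G}\neq0$.
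\end{prop}

\begin{proof}
Call a holomorphic function on a product of copies of $\C_+$ \emph{stable} if it is nowhere zero or identically zero. Products of stable functions are stable, and so are locally uniform limits, by Hurwitz's theorem.

We first recall Asano's contraction: if $F=A+Bz+Cw+Dzw$ is stable, where $A,B,C,D$ are functions of the other variables, then $A+D$ is stable. Suppose that $F$ is nowhere zero, and put $z=\frac{1+u}{1-u}$ and $w=\frac{1+v}{1-v}$. Then
\[
(1-u)(1-v)F=A'+B'u+C'v+D'uv
\]
has no zeros with $|u|,|v|<1$. Taking $u=v$ shows that $A'\neq0$ and $|D'|\leq|A'|$. So $A'+rD'$ is nowhere zero for $0<r<1$, and $A'+D'=2(A+D)$ is stable. Regarding $a$ and $b$ as variables, we conclude that the operators with stable symbols are closed under tensor products, products, partial traces and limits.

Now $\Pi$ is a limit of products of the projections which symmetrise two qubits. So by the Trotter formula, it suffices to consider these projections and the exponentials of the one-qubit and two-qubit terms of $-G$. Up to positive factors, the one-qubit symbols are
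\[
1+rzw\quad(r>0),\qquad 1+zw+cz,\qquad 1+zw+cw\quad(c\in\C_+).
\]
Dividing by $z$ or $w$ shows that these do not vanish on $\C_+^2$. The two-qubit symbols are positive multiples of
\begin{gather*}
(1+z_1w_1)(1+z_2w_2)+r(1+z_1w_2)(1+z_2w_1),\\
(1+z_1w_1)(1+z_2w_2)+r(z_1+z_2)(w_1+w_2),
\end{gather*}
with $r\geq0$. After division by $w_1w_2$, both have the form
\begin{equation}\label{eq-cross}
(\xi_1-\eta_1)(\xi_2-\eta_2)+r(\xi_1-\eta_2)(\xi_2-\eta_1)\qquad(\xi_j,-\eta_j\in\C_+):
\end{equation}
take $(\xi_1,\xi_2,-\eta_1,-\eta_2)$ to be $(z_1,z_2,w_1^{-1},w_2^{-1})$ for the first and $(z_1,w_2^{-1},w_1^{-1},z_2)$ for the second. The map $\varphi(\xi)=(\xi-\eta_1)/(\xi-\eta_2)$ takes $\C_+$ onto a disc or a point, and omits $0$. By convexity $\varphi(\xi_1)+r\varphi(\xi_2)\neq0$, and so \eqref{eq-cross} is non-zero.

Thus the symbols in the statement are stable. They are not identically zero, since they are positive when all the variables are positive. The same argument applies when $a=b=0$.
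\end{proof}

When $\lambda=0$ we write $Z(a,b)=\Tr_{\mathcal H}e^{-\beta G}$. If $Z(a,b)\neq0$, we set
\[
\langle X\rangle=\frac{\Tr_{\mathcal H}(Xe^{-\beta G})}{Z(a,b)},\qquad p_x=\frac{\langle T_x^+\rangle}{s},\qquad q_x=\frac{\langle T_x^-\rangle}{s}.
\]

\begin{lemma}\label{lem-site}
Let $\lambda=0$ and $x\in\Lambda$.
\begin{enumerate}
\item If $a,b\in\C_+^\Lambda$, then $\re p_x\geq0$, $\re q_x\geq0$ and
\[
\big(\im(p_x\bar q_x)\big)^2\leq4\re p_x\,\re q_x.
\]
\item If $\im a_y>0>\im b_y$ for all $y$, then $Z(a,b)\neq0$, $\im p_x\geq0\geq\im q_x$ and
\[
\big(\im(p_x\bar q_x)\big)^2\leq-4\im p_x\,\im q_x.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Transposition followed by the flip fixes $G$ and changes the sign of $S_x^{(3)}$. So $\langle S_x^{(3)}\rangle=0$. Hence the partial trace of $\Pi e^{-\beta G}$ over all qubits but one at $x$ has symbol $\frac12Z(a,b)(1+zw+q_xz+p_xw)$. By Proposition~\ref{prop-LY}, for $z\in\C_+$ this has no zero $w\in\C_+$, and so
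\[
\re\big((1+q_xz)(\bar p_x+\bar z)\big)\geq0.
\]
Letting $z\to iu$ gives $\re p_x+u\im(p_x\bar q_x)+u^2\re q_x\geq0$ for all $u\in\R$. This is (1).

(2) Conjugation by a rotation about the third axis shows that replacing $(a,b)$ by $(ia,-ib)$ leaves $Z$ unchanged and replaces $(p_x,q_x)$ by $(ip_x,-iq_x)$. Now apply (1).
\end{proof}

\subsection{The lowest excitation}

The next lemma reduces the study of the gap to that of a level crossing in a uniform field. Inequality \eqref{eq-Rayleigh} in its proof is the usual Rayleigh inequality for stable polynomials \cite{Bra}.

\begin{lemma}\label{lem-lowest}
Let $h\geq0$. Then $\psi_0$ is the unique ground state of $H(h)$, the function $k\mapsto E_k(h)$ is convex, and
\[
\Delta(h)=E_1(h)-E_0(h)\geq 2d/V.
\]
\end{lemma}

\begin{proof}
We drop $h$ from the notation. Letting $\beta\to\infty$ in Lemma~\ref{lem-GD} gives $E_k-\gamma k\geq E-V\gamma^2/8d$ for all $\gamma\in\R$. Hence $E_k\geq E+2dk^2/V$, and $\psi_0$ is the unique ground state.

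Let $K(z,w)$ be the symbol of $\Pi e^{-\beta H(h)}$. Each of its monomials has the same degree in $z$ as in $w$. Setting every $z_j$ and $w_j$ equal to $\sqrt u$ gives a polynomial $\sum_kc_ku^{k+sV}$, and by Proposition~\ref{prop-LY} all its zeros lie in $(-\infty,0]$. So $c_k^2\geq c_{k-1}c_{k+1}$ by Newton's inequalities. Since $\psi_k$ has positive coordinates, $-\beta^{-1}\log c_k\to E_k$ as $\beta\to\infty$. Thus $E_k$ is convex in $k$. It is also even, so $E_k\geq E_1$ for $k\neq0$.

It remains to exclude the possibility that the whole eigenspace of $E_0+\Delta$ lies in the subspace where $S^{(3)}=0$. Since $K(iz,-iw)=K(z,w)$, the polynomial $K$ has no zeros in the domain where $\im z_j>0>\im w_j$ for all $j$. It is affine in $z_j$, and so $\im(K^{-1}\partial_{z_j}K)\leq0$ in this domain. The same holds at boundary points where $K\neq0$. At a real point with $K\neq0$ the imaginary part vanishes, and moving $w_j$ into the lower half-plane gives
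\begin{equation}\label{eq-Rayleigh}
\partial_{w_j}\partial_{z_j}\log K\geq0 .
\end{equation}

Identify a vector $\phi$ with the polynomial $\phi(z)=\sum_\sigma\langle\sigma|\phi\rangle\prod_jz_j^{\sigma_j}$. Let $\phi_1,\dots,\phi_r$ be a real orthonormal basis for the eigenspace of $E_0+\Delta$, and put $F_l=\phi_l/\psi_0$. If $S^{(3)}\phi_l=0$ for all $l$, then each $F_l$ is homogeneous of degree $0$, and so its partial derivatives are odd. At a point $(z,-z)$ with all $z_j>0$ we have $\psi_0(z)\psi_0(-z)\neq0$. The eigenfunction expansion of $K$ then gives, as $\beta\to\infty$,
\[
e^{\beta\Delta}\,\partial_{w_j}\partial_{z_j}\log K\to\sum_l(\partial_jF_l)(z)\,(\partial_jF_l)(-z)=-\sum_l(\partial_jF_l)(z)^2 .
\]
By \eqref{eq-Rayleigh}, each $F_l$ is constant. This is impossible because $\phi_l$ is orthogonal to $\psi_0$.
\end{proof}

\section{Complex rotations of the staggered field}\label{sec-rotation}

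In this section we fix $\beta>0$ and $\gamma>0$, and prove the estimates needed for the main theorem. For $h>0$ and $\zeta\in\C\setminus\{0\}$, let
\[
G(h,\zeta)=H-\gamma S^{(1)}-\tfrac h2\big(\zeta N^-+\zeta^{-1}N^+\big).
\]
This is \eqref{eq-G} with
\begin{equation}\label{eq-ab}
\lambda=0,\qquad a_x=h\zeta+\epsilon_x\gamma,\qquad b_x=h\zeta^{-1}+\epsilon_x\gamma .
\end{equation}
We write $Z(h,\zeta)$, $p_x(\zeta)$ and $q_x(\zeta)$ for the corresponding quantities; they are real for real $\zeta$. When $\zeta=e^{i\phi}$ with $\phi$ real,
\begin{equation}\label{eq-hermitian}
G(h,e^{i\phi})=H-\gamma S^{(1)}-h\big(N^{(1)}\cos\phi+N^{(2)}\sin\phi\big)
\end{equation}
is self-adjoint, and $\phi$ is the angle between the two fields. The flip and the shift give
\begin{equation}\label{eq-sym}
\begin{gathered}
Z(h,\zeta)=Z(h,\zeta^{-1})=Z(h,-\zeta),\qquad q_x(\zeta)=p_x(\zeta^{-1}),\\
p_y(\zeta)=-p_x(-\zeta)\quad\text{if }\epsilon_y=-\epsilon_x.
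\end{gathered}
\end{equation}

Write $\zeta=e^\theta$. Where $Z\neq0$, we define functions of $(h,\theta)$ by
\begin{gather*}
P_x=\zeta^{-1}p_x(\zeta),\qquad Q_x=\zeta\,q_x(\zeta),\\
\mu=\frac1{2V}\sum_x(P_x+Q_x),\qquad t=\frac1{2V}\sum_x(P_x-Q_x).
\end{gather*}
Thus $\mu$ is the staggered magnetisation along the rotated field, and $t$ measures the torque on it. If $f=(\beta sV)^{-1}\log Z(h,e^\theta)$, then
\begin{equation}\label{eq-df}
\partial_hf=\mu\quad\text{and}\quad\partial_\theta f=-ht.
\end{equation}

We say that a pair $(h,\theta)$ with $h>0$ and $\theta\geq0$ is \emph{admissible} if $Z(h,e^{\theta'})\neq0$ for all $\theta'\in[0,\theta]$. This is an open condition, and $(h,0)$ is always admissible.

\begin{prop}\label{prop-speed}
Let $(h,\theta)$ be admissible and let $0<m<1$. Suppose that $P_x\geq m$ and $Q_x\geq m$ at $(h,\theta)$, for all $x$. Then
\[
h\,|\partial_ht|\leq\sqrt{1-m^2}\;(\mu+\partial_\theta t)\quad\text{at }(h,\theta).
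\]
\end{prop}

\begin{proof}
Let $\zeta=e^\theta$. By \eqref{eq-ab}, Lemma~\ref{lem-site}(2) applies at $\zeta+i\varepsilon$ for $\varepsilon>0$. Letting $\varepsilon\to0$ and keeping the leading terms gives
\[
p_x'\geq0\geq q_x'\quad\text{and}\quad(p_x'q_x-p_xq_x')^2\leq-4p_x'q_x',
\]
where the prime denotes $\partial_\zeta$. Put
\[
A_x=p_x'=P_x+\partial_\theta P_x,\qquad B_x=-\zeta^2q_x'=Q_x-\partial_\theta Q_x .
\]
Then $A_x,B_x\geq0$, and
\[
m^2(A_x+B_x)^2\leq(A_xQ_x+B_xP_x)^2\leq4A_xB_x .
\]
Hence $|A_x-B_x|\leq\sqrt{1-m^2}\,(A_x+B_x)$. Averaging over $x$ gives
\[
|t+\partial_\theta\mu|\leq\sqrt{1-m^2}\;(\mu+\partial_\theta t).
\]
Finally, $\partial_\theta\mu=-t-h\,\partial_ht$ by \eqref{eq-df}.
\end{proof}

To apply Proposition~\ref{prop-speed} we need to estimate $P_x$ and $Q_x$ at real $\theta$, where $G$ is far from self-adjoint. We do this by transferring information from the circle $|\zeta|=1$.

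By Lemma~\ref{lem-site}(2), $p_x$ is holomorphic with non-negative imaginary part in the upper half-plane. So it has a Nevanlinna representation
\begin{equation}\label{eq-Nev}
p_x(\zeta)=c_x+\int_{\R\cup\{\infty\}}\frac{1+u\zeta}{u-\zeta}\,d\rho_x(u),
\end{equation}
where $c_x\in\R$, $\rho_x$ is a finite positive measure, and the integrand is $\zeta$ at $u=\infty$. By reflection, \eqref{eq-Nev} also holds in the lower half-plane. By \eqref{eq-sym} and uniqueness of the representation, if $\epsilon_y=-\epsilon_x$ then $c_y=-c_x$ and $\rho_y$ is the image of $\rho_x$ under $u\mapsto-u$. So $\rho=V^{-1}\sum_x\rho_x$ is symmetric, $\rho_x\leq2\rho$, and every $\rho_x$ has the same total mass $\|\rho\|$. Define a measure $\nu$ and functions $D_\theta$ on $\R$ by
\[
d\nu(u)=\frac{d\rho(u)}{1+u^2},\qquad D_\theta(u)=\Big(1-\frac{4u^2\cosh^2\theta}{(1+u^2)^2}\Big)^{-1}.
\]
The constants $c_x$ and all these measures depend on $h$, but not on $\theta$.

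Averaging \eqref{eq-Nev} over $x$ and using the symmetry of $\rho$ gives
\[
\frac1V\sum_x\frac{p_x(\zeta)}{\zeta}=\int\frac{1+u^2}{u^2-\zeta^2}\,d\rho(u).
\]
Subtracting the same formula with $\zeta^{-1}$ in place of $\zeta$, we obtain
\begin{equation}\label{eq-t}
t=\sinh2\theta\int D_\theta\,d\nu .
\end{equation}

Suppose that $(h,\theta)$ is admissible. By \eqref{eq-sym}, each $p_x$ is holomorphic near the intervals $\pm[e^{-\theta},e^\theta]$ and is real on the real axis there. By Stieltjes inversion, the support of $\rho$ does not meet these intervals. So \eqref{eq-Nev} holds at $\zeta=e^{\pm\theta}$, \eqref{eq-t} holds at $\theta$, and
\begin{equation}\label{eq-support}
2|u|\cosh\theta<1+u^2\quad\text{for $u$ in the support of $\nu$}.
\end{equation}
In particular, $t(h,\cdot)$ is non-negative and non-decreasing on $[0,\theta]$.

\begin{lemma}\label{lem-measure}
For all $h>0$ and $x\in\Lambda$,
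\[
|c_x|\leq\gamma,\qquad m_\beta(h)-\frac{\gamma^2}{4h}\leq\|\rho\|\leq1,\qquad\|\nu\|\leq\frac{\gamma^2}{4h}.
\]
\end{lemma}

\begin{proof}
Let $g(h,\gamma,\phi)$ be the value of $f$ for the self-adjoint operator \eqref{eq-hermitian}; here $h$ and $\gamma$ may be any real numbers. The function $g$ is convex in $h$ and in $\gamma$, and $g(h,0,\phi)$ does not depend on $\phi$. Since $8ds\geq4$, Lemma~\ref{lem-GD} gives
\begin{equation}\label{eq-g}
0\leq g(h,\gamma,\phi)-g(h,0,0)\leq\gamma^2/4 .
\end{equation}

At $\zeta=i$, \eqref{eq-Nev} reads $p_x(i)=c_x+i\|\rho\|$. Since $\epsilon_xc_x$ does not depend on $x$, it follows that
\[
\epsilon_xc_x=\frac{\langle S^{(1)}\rangle}{sV}=\partial_\gamma g(h,\gamma,\tfrac\pi2),\qquad
\|\rho\|=\frac{\langle N^{(2)}\rangle}{sV}=\partial_hg(h,\gamma,\tfrac\pi2).
\]
In particular $\|\rho\|\leq1$. By convexity and \eqref{eq-g},
\begin{gather*}
0\leq\epsilon_xc_x\leq\frac{g(h,2\gamma,\frac\pi2)-g(h,\gamma,\frac\pi2)}{\gamma}\leq\gamma,\\
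\|\rho\|\geq\frac{g(h,\gamma,\frac\pi2)-g(0,\gamma,\frac\pi2)}{h}\geq m_\beta(h)-\frac{\gamma^2}{4h}.
\end{gather*}
Finally, for $0<\phi<\frac\pi2$ we have $D_{i\phi}\geq1$. So \eqref{eq-df} and \eqref{eq-t} give
\[
\partial_\phi g=h\sin2\phi\int D_{i\phi}\,d\nu\geq h\|\nu\|\sin2\phi .
\]
Integrating over $(0,\frac\pi2)$ and using \eqref{eq-g} gives $h\|\nu\|\leq\gamma^2/4$.
\end{proof}

The next proposition says that the magnetisation remains under control as long as $t$ is small, and that $t$ can only reach a fixed small value by increasing very steeply.

\begin{prop}\label{prop-apriori}
Let $(h,\theta)$ be admissible with $h\leq1$ and $\theta\geq1$, and suppose that $\delta:=\gamma h^{-1/2}\cosh\theta\leq1$. Then, at $(h,\theta)$,
\begin{enumerate}
\item every $P_x$ and $Q_x$ lies between $m_\beta(h)-7\delta-32t$ and $1+6\delta+32t$;
\item $\partial_\theta t\geq4t^2/\delta^2$.
\end{enumerate}
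\end{prop}

\begin{proof}
Write $R=\cosh\theta$ and $D=D_\theta$.

(1) By \eqref{eq-sym}, $P_x$ and $Q_x$ are the values of $p_x(z)/z$ at $z=e^{\theta}$ and $z=e^{-\theta}$. For either choice of $z$, \eqref{eq-Nev} gives
\[
\frac{p_x(z)}z-\|\rho\|=\frac{c_x}z+\int_\R\frac{2R}{u-z}\,d\rho_x(u).
\]
Let $u$ be in the support of $\nu$ and put $v=|u|$. By \eqref{eq-support},
\begin{align*}
\frac{(1+v^2)^2}{D(u)}&=(1+v^2+2vR)(v-z)(v-z^{-1})\\
&\leq2(1+v^2)\,|u-z|\,(v+2R).
\end{align*}
Using \eqref{eq-support} again,
\[
vD(u)=v+\frac{4v^3R^2}{(1+v^2)^2}D(u)\leq v+2RD(u).
\]
Together these show that $(1+u^2)/|u-z|\leq2|u|+8RD(u)$. Since $\rho_x\leq2\rho$ and $z^{-1}\leq2R$,
\[
\Big|\frac{p_x(z)}z-\|\rho\|\Big|\leq2R|c_x|+8R\int|u|\,d\nu+32R^2\int D\,d\nu .
\]
We estimate the three terms using Lemma~\ref{lem-measure}. The first is at most $2\delta$, because $h\leq1$. The second is at most $8R\|\nu\|^{1/2}\|\rho\|^{1/2}\leq4\delta$, by the Cauchy--Schwarz inequality. The third is at most $32t$ by \eqref{eq-t}, because $R^2\leq\sinh2\theta$ for $\theta\geq1$. Since $m_\beta(h)-\delta\leq\|\rho\|\leq1$, this proves (1).

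(2) We have $\partial_\theta D=2\tanh\theta\,(D^2-D)$. So differentiating \eqref{eq-t} gives
\[
\partial_\theta t=\int\big(2D+4D^2\sinh^2\theta\big)\,d\nu .
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem-measure},
\[
t^2\leq4R^2\sinh^2\theta\,\|\nu\|\int D^2\,d\nu\leq R^2\|\nu\|\,\partial_\theta t\leq\frac{\delta^2}4\,\partial_\theta t.\qedhere
\]
\end{proof}

\section{Main results}\label{sec-main}

We can now state the two-sided bound for the gap.

\begin{thm}\label{thm-main}
Suppose that $m_*>0$, and let $\alpha\geq\frac12$ satisfy $\alpha>\sqrt{1-m_*^2}$. Then there exist $c,C>0$, depending only on $d$, $s$ and $\alpha$, such that
\[
c\,\big(h^\alpha+V^{-1}\big)\leq\Delta(h)\leq C\,\big(h^{1/2}+V^{-1}\big)
\]
for all even $L\geq4$ and all $h\in[0,1]$. In particular, if $m_*^2>\frac34$ then
\begin{equation}\label{eq-sqrt}
c\,\big(\sqrt h+V^{-1}\big)\leq\Delta(h)\leq C\,\big(\sqrt h+V^{-1}\big).
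\end{equation}
\end{thm}

The lower bound comes from the following criterion, which concerns a single torus and a single value of the field.

\begin{prop}\label{prop-criterion}
Let $0<m<1$, and let $\alpha\geq\frac12$ satisfy $\alpha>\sqrt{1-m^2}$. There exists $c>0$, depending only on $m$ and $\alpha$, such that if $0<h_0\leq1$ and $m_\infty(h_0)\geq m$, then $\Delta(h_0)>ch_0^\alpha$.
\end{prop}

\begin{proof}
Choose $\eta>0$ such that $m_1:=m-40\eta>0$ and $\kappa:=\sqrt{1-m_1^2}<\alpha$. Note that $\eta<\frac1{40}$. Then choose $c>0$ such that
\begin{equation}\label{eq-c}
3c\leq\eta\quad\text{and}\quad(\alpha-\kappa)\frac{4\eta^2}{9c^2}>2 .
\end{equation}
Suppose that $\Delta(h_0)\leq ch_0^\alpha$. We apply the results of \S\ref{sec-rotation} with $\gamma=\Delta(h_0)$, which is positive by Lemma~\ref{lem-lowest}, and with any $\beta$ so large that $m_\beta(h_0)\geq m-\eta$. Then $m_\beta(h)\geq m-\eta$ for all $h\geq h_0$.

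Consider the path
\[
\theta(h)=1+\alpha\log(h/h_0)\qquad(h_0\leq h\leq1).
\]
Along it $\theta\geq1$ and, since $\alpha\geq\frac12$,
\begin{equation}\label{eq-delta}
\delta=\gamma h^{-1/2}\cosh\theta(h)\leq\gamma h^{-1/2}e^{\theta(h)}\leq3c\,h^{\alpha-1/2}\leq3c\leq\eta .
\end{equation}
When $(h,\theta(h))$ is admissible we put $\Phi(h)=t(h,\theta(h))$. Say that $h$ is \emph{good} if $(h,\theta(h))$ is admissible and $\Phi(h)<\eta$. The good points form a relatively open subset of $[h_0,1]$.

\begin{claimA*}
The point $h=1$ is good.
\end{claimA*}

By \eqref{eq-delta}, $e^{\theta(1)}<\gamma^{-1}$. When $h=1$ and $\gamma<\zeta<\gamma^{-1}$, all the $a_x$ and $b_x$ in \eqref{eq-ab} are positive, and so $Z(1,\zeta)\neq0$ by Proposition~\ref{prop-LY}. Thus $(1,\theta)$ is admissible whenever $0\leq\theta<\log\gamma^{-1}$, and in particular for $\theta=\theta(1)$. Letting $\theta\to\log\gamma^{-1}$ in \eqref{eq-support} gives $|u|\leq\gamma(1+u^2)$ on the support of $\nu$. So $D_{\theta(1)}\leq(1-4\delta^2)^{-1}\leq2$ there. By \eqref{eq-t} and Lemma~\ref{lem-measure},
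\[
\Phi(1)\leq4\cosh^2\theta(1)\,\|\nu\|\leq\delta^2<\eta .
\]
This proves Claim~A.

\begin{claimB*}
Let $h_0\leq h_1<1$, and suppose that every point of $(h_1,1]$ is good. Then $(h_1,\theta(h_1))$ is admissible and $\Phi(h_1)\leq\eta$.
\end{claimB*}

Let $0\leq\theta\leq\theta(h_1)$ and $h\in(h_1,1]$. Then $0\leq t(h,\cdot)\leq\eta$ on $[0,\theta]$, and so \eqref{eq-df} gives
\[
Z(h,e^\theta)\geq Z(h,1)\,e^{-\beta sVh\eta\theta}.
\]
Letting $h\downarrow h_1$ shows that $Z(h_1,e^\theta)>0$. So $(h_1,\theta(h_1))$ is admissible, and $\Phi(h_1)\leq\eta$ by continuity. This proves Claim~B.

\begin{claimC*}
If $(h,\theta(h))$ is admissible and $\Phi(h)=\eta$, then $\Phi'(h)>0$.
\end{claimC*}

By Proposition~\ref{prop-apriori}(1) and \eqref{eq-delta}, all the $P_x$ and $Q_x$ lie in $[m_1,2]$ at $(h,\theta(h))$. So Proposition~\ref{prop-speed} gives $h\,\partial_ht\geq-\kappa(2+\partial_\theta t)$. Using Proposition~\ref{prop-apriori}(2), \eqref{eq-delta} and \eqref{eq-c}, we obtain
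\[
h\,\Phi'(h)=h\,\partial_ht+\alpha\,\partial_\theta t\geq(\alpha-\kappa)\,\partial_\theta t-2\geq(\alpha-\kappa)\frac{4\eta^2}{9c^2}-2>0 .
\]
This proves Claim~C.

If some point of $[h_0,1]$ is not good, then there is a largest such point $h_1$, and $h_1<1$ by Claim~A. By Claim~B, $(h_1,\theta(h_1))$ is admissible and $\Phi(h_1)=\eta$. By Claim~C, $\Phi>\eta$ immediately to the right of $h_1$, which is impossible. So $h_0$ is good: the pair $(h_0,1)$ is admissible and $t(h_0,1)<\eta$. Since $D_0\leq D_1$ on the support of $\nu$ and $\sinh2>2$, \eqref{eq-t} now gives
\begin{equation}\label{eq-final}
\partial_\theta t(h_0,0)=2\int D_0\,d\nu\leq t(h_0,1)<1 .
\end{equation}

Let $G_0=G(h_0,1)=H-h_0N^{(1)}-\gamma S^{(1)}$, and let
\[
B_\beta=\frac1{\Tr e^{-\beta G_0}}\int_0^1\Tr\big(N^{(2)}e^{-r\beta G_0}N^{(2)}e^{-(1-r)\beta G_0}\big)\,dr .
\]
In the Gibbs state of $G_0$ we have $\langle N^{(2)}\rangle=0$. So by \eqref{eq-hermitian}, the second derivative of $\log Z(h_0,e^{i\phi})$ at $\phi=0$ is $\beta^2h_0^2B_\beta-\beta h_0\langle N^{(1)}\rangle$. By \eqref{eq-df} it also equals $\beta sVh_0\,\partial_\theta t(h_0,0)$. Hence \eqref{eq-final} implies that
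\begin{equation}\label{eq-Duhamel}
\beta h_0B_\beta\leq2sV\quad\text{for all large }\beta .
\end{equation}

On the other hand, a rotation takes $G_0$ to $H(h_0)-\gamma S^{(3)}$ and $N^{(2)}$ to $N^{(1)}$. By Lemma~\ref{lem-lowest}, $\gamma=E_1(h_0)-E_0(h_0)$ and $E_k(h_0)$ is convex in $k$. So both $\psi_0$ and $\psi_1$ are ground states of $H(h_0)-\gamma S^{(3)}$. All terms in the eigenvector expansion of $B_\beta$ are non-negative, and therefore
\[
B_\beta\geq(2s+1)^{-V}\big|\langle\psi_1,N^{(1)}\psi_0\rangle\big|^2 .
\]
The right-hand side does not depend on $\beta$. It is non-zero, because $\langle\psi_1,N^{(1)}\psi_0\rangle=\frac12\langle\psi_1,N^+\psi_0\rangle$ and the vectors $\psi_0$ and $\psi_1$ have positive coordinates. This contradicts \eqref{eq-Duhamel}.
\end{proof}

We also need to know that a field of order $V^{-2}$ is enough to align the N\'eel order. The proof uses low-lying trial states in the manner of \cite{KT1}.

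\begin{lemma}\label{lem-KT}
Let $0<m<m_*$. There exist $K>0$ and $L_0$ such that $m_\infty(h)\geq m$ whenever $L\geq L_0$ and $h\geq KV^{-2}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the ground state of $H$, and take expectations in $\Omega$. Put $\mathbf n=\bN/sV$ and $n=N^{(3)}/sV$. The components of $\mathbf n$ have norm $1$, and their commutators have norm $O(V^{-1})$. Since $\Omega$ is rotation invariant, $\langle n^{2k}\rangle$ is the average of $\langle(\mathbf u\cdot\mathbf n)^{2k}\rangle$ over unit vectors $\mathbf u$. So for fixed $k$,
\[
\langle n^{2k}\rangle=\frac{\langle(\mathbf n\cdot\mathbf n)^k\rangle}{2k+1}+O(V^{-1})\geq\frac{\langle\mathbf n\cdot\mathbf n\rangle^k}{2k+1}+O(V^{-1}).
\]
Choose $m<r_1<r_2<m_*$, and then $k$ such that $m_*^{2k}/(2k+1)>r_2^{2k}$. The spectral measure of $n$ in $\Omega$ is symmetric. So there exists $\varepsilon>0$ such that, for all large $L$, it gives mass at least $\varepsilon$ to $[r_2,1]$.

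Fix a real Lipschitz function $\chi$ which is $0$ on $[-1,r_1]$ and $1$ on $[r_2,1]$, and let $\xi=\chi(n)\Omega$. Then $\|\xi\|^2\geq\varepsilon$ and $\langle\xi,n\xi\rangle\geq r_1\|\xi\|^2$. The operator $H$ is a sum of $O(V)$ terms of bounded norm, each of which shifts $n$ by $0$ or $\pm2/sV$. Hence
\[
\langle\xi,(H-E(0))\xi\rangle=\tfrac12\big\langle[\chi(n),[H,\chi(n)]]\big\rangle=O(V^{-1}).
\]
Using $\xi$ as a trial vector gives $E(h)\leq E(0)+C_1V^{-1}-r_1sVh$, with $C_1$ independent of $L$ and $h$. So we may take $K=C_1/(s(r_1-m))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Choose $m\in(0,m_*)$ with $\alpha>\sqrt{1-m^2}$, and let $K$ and $L_0$ be as in Lemma~\ref{lem-KT}. By increasing $L_0$ we may assume that $KV^{-2}\leq1$ for $L\geq L_0$. For each of the finitely many $L<L_0$, $\Delta$ is bounded on $[0,1]$ and is at least $2d/V$. So we may assume that $L\geq L_0$.

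By Lemma~\ref{lem-lowest}, $\Delta(h)\geq2d/V$ for all $h$. If $h\leq KV^{-2}$, then $h^\alpha\leq\sqrt K/V$, and the lower bound follows. If $KV^{-2}\leq h\leq1$, then it follows from Proposition~\ref{prop-criterion}.

The upper bound is a standard sum-rule estimate. Suppose first that $KV^{-2}\leq h\leq1$. Let $A=H(h)-E(h)$ and $\xi=S^{(2)}\psi_0$. Since $[H(h),S^{(2)}]=ihN^{(1)}$, we have $A\xi=ihN^{(1)}\psi_0$. With expectations in $\psi_0$, it follows that
\begin{align*}
\langle\xi,A\xi\rangle&=\tfrac12\big\langle[S^{(2)},[H(h),S^{(2)}]]\big\rangle=\tfrac h2\langle N^{(3)}\rangle,\\
\langle\xi,A^3\xi\rangle&=\tfrac{h^2}2\big\langle[N^{(1)},[H(h),N^{(1)}]]\big\rangle\leq C_2h^2V,
\end{align*}
where $C_2$ depends only on $d$ and $s$. By concavity of $E$,
\[
\langle N^{(3)}\rangle=-E'(h)\geq sVm_\infty(h)\geq sVm.
\]
Since $A^3\geq\Delta(h)^2A$, we obtain $\Delta(h)^2\leq2C_2h/sm$. Finally, if $h\leq KV^{-2}$ then, because $\|N^{(3)}\|=sV$,
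\[
\Delta(h)\leq\Delta(KV^{-2})+2sK/V=O(V^{-1}).\qedhere
\]
\end{proof}

To verify the hypothesis of Theorem~\ref{thm-main} we use the lower bounds on N\'eel order which follow from the infrared bound \cite{DLS,KLS}. Let $Y_d=d^{-1}\sum_{j=1}^d\cos k_j$, where the $k_j$ are independent and uniformly distributed on $[-\pi,\pi]$, and set
\[
I_d=\mathbb E\sqrt{\frac{1+Y_d}{1-Y_d}},\qquad J_d=\mathbb E\bigg(\max(Y_d,0)\sqrt{\frac{1+Y_d}{1-Y_d}}\bigg).
\]
Let $w=-E(0)/dV$. Then, as $L\to\infty$, the ground state of $H$ satisfies
\begin{equation}\label{eq-KLS}
\frac{\langle\bN\cdot\bN\rangle}{V^2}\geq\max\Big\{w-J_d\sqrt{3w/2},\ s(s+1)-I_d\sqrt{3w/2}\Big\}-o(1).
\end{equation}
See \cite[Theorem~3.2 and Table~1]{BU2} for this form of the bounds and for the values $I_2\approx1.393$, $J_2\approx0.6468$ and $J_3\approx0.3499$.

\begin{cor}\label{cor-sqrt}
The square-root law \eqref{eq-sqrt} holds if $d=2$ and $s\geq3$, if $d\geq3$ and $s\geq2$, and for every $s$ if $d$ is sufficiently large. In particular, it holds for all but finitely many pairs $(d,s)$ with $d\geq2$.
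\end{cor}

\begin{proof}
We have $J_d=\mathbb E\,\varphi(Y_d)$ for a non-negative convex function $\varphi$ on $[-1,1)$ with $\varphi(0)=0$, and $(Y_d)$ is a reverse martingale which converges to $0$. By Jensen's inequality, $J_d$ is non-increasing and the family $(\varphi(Y_d))_{d\geq2}$ is uniformly integrable. Hence $J_d\to0$. Put $b_d=J_d\sqrt{3/2}$. Then $b_2<0.8$, $b_d<0.43$ for $d\geq3$, and $b_d\to0$.

The classical N\'eel state shows that $w\geq s^2$, and $w-b_d\sqrt w$ is increasing for $w\geq\frac14$. So \eqref{eq-KLS} gives
\begin{equation}\label{eq-mbound}
m_*^2\geq1-b_d/s .
\end{equation}
Thus $m_*^2>\frac34$ whenever $s>4b_d$. This covers all the cases in the statement except $(d,s)=(2,3)$. In that case the first entry of the maximum in \eqref{eq-KLS} exceeds $6.86$ if $\sqrt w\geq3.05$, and the second exceeds $12-1.71\cdot3.05>6.78$ if $\sqrt w\leq3.05$. So $m_*^2\geq6.78/9>\frac34$.
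\end{proof}

\begin{example}\label{ex-small}
Let $(d,s)\neq(2,\frac12)$. Then $b_d<s$, and by \eqref{eq-mbound} Theorem~\ref{thm-main} applies with every $\alpha\geq\frac12$ such that $\alpha>\sqrt{b_d/s}$. For spin $\frac12$ on the cubic lattice this gives $\Delta(h)\geq ch^{0.93}$, and for spin $1$ on the square lattice it gives $\Delta(h)\geq ch^{0.9}$, uniformly in the volume. For spin $\frac12$ on the square lattice, \eqref{eq-mbound} gives no information (see \cite{CWNSK} for recent work on N\'eel order in that model), but $m_*>0$ is all that is needed for some exponent $\alpha<1$.
\end{example}

\begin{remark}
By Lemma~\ref{lem-lowest}, $\psi_0$ is the unique ground state of $H(h)-\gamma S^{(3)}$ precisely when $|\gamma|<\Delta(h)$. So \eqref{eq-sqrt} also says that the least uniform field which magnetises the system along the axis of the staggered field has order $\sqrt h+1/V$. The lower bound also passes to infinite volume: if \eqref{eq-sqrt} holds and $\omega$ is a weak$^*$ limit of the ground states of $H(h)$, then
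\[
\omega\big(X^*[H(h),X]\big)\geq c\sqrt h\,\big(\omega(X^*X)-|\omega(X)|^2\big)
\]
for every local observable $X$.
\end{remark}

\section{Low-lying eigenvalues in zero field}\label{sec-tower}

Suppose that $m_*>0$. Then for each $n$ there exists $\lambda$ such that, for all large $L$, the operator $H$ has at least $n$ eigenvalues below $E(0)+\lambda/V$ \cite{KT2,Tas}. In this section we show that, under the square-root law, a fixed window of this size contains only boundedly many eigenvalues. We remove the staggered field in dyadic steps. At each step the gap suppresses the excited states, and analyticity in $h$ carries this information to the next scale.

\begin{cor}\label{cor-tower}
Suppose that $m_*^2>\frac34$; for example, let $(d,s)$ be as in Corollary~\ref{cor-sqrt}. Then there exist $\tau,C>0$ such that
\[
\Tr e^{-\tau V(H-E(0))}\leq C\quad\text{for all even }L\geq4 .
\]
Consequently, for every $\lambda\geq0$, the operator $H$ has at most $Ce^{\tau\lambda}$ eigenvalues, counted with multiplicity, in $[E(0),E(0)+\lambda/V]$.
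\end{cor}

\begin{proof}
Let $c$ be as in \eqref{eq-sqrt}, and put
\[
F_\beta(h)=\log\Tr e^{-\beta(H(h)-E(h))}.
\]
Then $F_\beta(h)$ is non-negative and non-increasing in $\beta$, and for $0\leq h\leq1$ and $\beta'\geq0$,
\begin{equation}\label{eq-decay}
F_{\beta+\beta'}(h)\leq e^{F_{\beta+\beta'}(h)}-1\leq e^{-c\beta'\sqrt h}\big(e^{F_\beta(h)}-1\big).
\end{equation}

We first extend $F_\beta$ to complex fields. Apply Proposition~\ref{prop-LY} and Lemma~\ref{lem-site}(1) with $a_x=b_x=z$. They show that $(\beta sV)^{-1}\log\Tr e^{-\beta(H-zN^{(1)})}$ is holomorphic on $\C_+$, and that its derivative has non-negative real part. This derivative lies in $[0,1]$ for $z>0$. So by the Schwarz lemma it has modulus at most $7$ on each disc
\[
U_h=\{z:|z-h|\leq3h/4\}\qquad(h>0).
\]
Letting $\beta\to\infty$ and using Vitali's theorem, we see that $-E(h)/sV$ has a holomorphic extension to $\C_+$ whose derivative obeys the same bound. Thus $F_\beta$ extends holomorphically to $\C_+$, and
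\begin{equation}\label{eq-disc}
|F_\beta(z)|\leq F_\beta(h)+11s\beta Vh\qquad(z\in U_h).
\end{equation}

By the two-constants theorem, applied to $U_h$ slit along $[h,3h/2]$, there is an absolute constant $\vartheta\in(0,1)$ with the following property. If $F$ is holomorphic near $U_h$, $|F|\leq B$ on $U_h$ and $|F|\leq\varepsilon$ on $[h,3h/2]$, where $\varepsilon\leq1\leq B$, then
\begin{equation}\label{eq-two}
|F|\leq\varepsilon^\vartheta B\quad\text{on }[h/2,h].
\end{equation}

Let $h_k=2^kV^{-2}$, and let $l$ be the largest integer with $2h_l\leq1$. Put $\tau_*=2c^{-1}\log(2s+1)$. Choose $A>0$, independently of $L$, so large that
\begin{equation}\label{eq-A}
\vartheta\big(cA2^{k/4}-1\big)\geq\log\big(1+11s(\tau_*+6A)2^k\big)\quad\text{for all }k\geq1 .
\end{equation}
Define $\tau_l=\tau_*$ and $\tau_{k-1}=\tau_k+A2^{-k/4}$ for $1\leq k\leq l$. Since $\sum_{k\geq1}2^{-k/4}<6$, every $\tau_k$ is at most $\tau:=\tau_*+6A$.

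We show by downward induction on $k$ that $F_{\tau_kV}\leq1$ on $[h_k,2h_k]$. Since $h_l>\frac14$, on $[h_l,2h_l]$ we have $\Delta\geq c/2$, and so
\[
F_{\tau_*V}\leq\log\big(1+(2s+1)^Ve^{-c\tau_*V/2}\big)=\log2 .
\]
Now suppose that the assertion holds for some $k\geq1$, and let $F=F_{\tau_{k-1}V}$. By \eqref{eq-decay}, $F\leq\exp(1-cA2^{k/4})\leq1$ on $[h_k,2h_k]$. By \eqref{eq-disc}, $|F|\leq1+11s\tau2^k$ on $U_{h_k}$. So \eqref{eq-two} and \eqref{eq-A} give $F\leq1$ on $[h_{k-1},h_k]$, which completes the induction.

Taking $k=0$ gives $F_{\tau V}(V^{-2})\leq1$. Since $\|H(V^{-2})-H\|=s/V$, it follows that $F_{\tau V}(0)\leq1+2s\tau$. This is the first assertion. Each eigenvalue in $[E(0),E(0)+\lambda/V]$ contributes at least $e^{-\tau\lambda}$ to the trace, which gives the second.
\end{proof}

\end{document}
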